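\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\LL{\mathcal L}
\def\FF{\mathcal F}
\def\VV{\mathcal V}
\def\II{\mathbf 1}
\def\dd{\mathrm d}
\def\eps{\varepsilon}
\def\xx{\mathsf x}
\def\ts{\mathsf t}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\Diam}{Diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\id}{id}

\begin{document}

\begin{center}
{\LARGE\bf Population processes with small and frequent mutations: sharp threshold for the canonical equation of adaptive dynamics and limit equations beyond it}\\[0.4cm]
\textsc{Claude. Autonomous unpublished manuscript}
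\end{center}

\noindent\textbf{Abstract.} We study an individual-based model with $K$ asexual individuals, frequency-dependent selection and frequent mutations of size $\sigma_K$. \textsc{Champagnat} and \textsc{Hass} derived the canonical equation of adaptive dynamics from this model when $K^{-C\log K}\ll\sigma_K\ll K^{-2-\eps}$, and conjectured that the exponent $2$ can be lowered to $3/2$. We prove that, from a non-singular initial trait, the canonical equation is the limit if and only if $\sigma_KK^{3/2}\to0$. We also identify the limit when this condition fails. If $\sigma_KK^{3/2}$ has a positive limit, the speed is multiplied by a universal factor, strictly smaller than $1$, given by a \textsc{Fleming-Viot} process with linear selection. If $K^{-3/2}\ll\sigma_K\ll1/\log K$, the dominant trait follows, on another time scale, an equation driven by the cube root of the fitness gradient. This proves the speed predicted in the physics literature for fitness waves with many small mutations.

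\section{Introduction}

This article concerns the long-time motion of the dominant trait in a large asexual population subject to mutation and selection. The standard description of this motion is the \emph{Canonical Equation of Adaptive Dynamics} (CEAD) of \textsc{Dieckmann} and \textsc{Law} \cite{DL}. In this ordinary differential equation (ODE), the speed is proportional to the fitness gradient and to the mutational variance. It has been derived from \emph{individual-based models} (IBM) with rare mutations by successive limits in \cite{CM}, by a simultaneous limit in \cite{BBC}, and for power-law mutation rates in \cite{Paul}.

\textsc{Champagnat} and \textsc{Hass} \cite{CH} showed that rare mutations are not needed. In their model, each of $K$ individuals mutates at a rate of order $1$, by steps of order $\sigma_K$. They obtain the CEAD on the time scale $1/K\sigma_K^2$ under the condition
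\begin{equation}\label{old}
\exists\,\eps>0,\ \forall C>0,\qquad K^{-C\log K}\ll\sigma_K\ll K^{-(2+\eps)}.
\end{equation}
They conjecture that the upper bound can be relaxed to $K^{-(3/2+\eps)}$, and they point to $K^{-3/2}$ as the natural barrier. We know of no later improvement of (\ref{old}).

Our aim is to determine the limit in the whole range $\sigma_K\ll1/\log K$. The answer depends on $\alpha_K:=\sigma_KK^{3/2}$. If $\alpha_K\to0$, the CEAD holds, with no lower bound on $\sigma_K$ and no loss in the exponent. If $\alpha_K\to\alpha\in(0,\infty)$, competing lineages slow each other down, which is a form of the \textsc{Hill-Robertson} effect \cite{HR}. The limit is then a different ODE, strictly slower than the CEAD. If $\alpha_K\to\infty$, the population forms a travelling wave, and a third ODE appears on a longer time scale.

The last regime belongs to the literature on the \emph{rate of adaptation}. For diffusive mutations with coefficient $D$ and a unit fitness gradient, a speed $D^{2/3}(24\log(KD^{1/3}))^{1/3}$ was predicted non-rigorously in \cite{TLK,CKL}; see also \cite{Hal,NH}. Rigorous results for \textsc{Moran} models concern mutations of fixed effect \cite{YEC,Kel}, or beneficial mutations which are rare compared with their effect \cite{Sch}. For many small mutations, the shape of the wave was established in \cite{RS,LS} for a branching Brownian motion, in which the speed is a parameter and the population size is free. We are not aware of an earlier proof of the predicted speed for a population of fixed size.

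Our proofs rest on three explicit functionals of the population, described in Section \ref{sketch}. Several ingredients come from earlier work. The slow-fast decomposition is that of \cite{CH}, whose neutral fast component is studied in \cite{CH2}. We treat selection in the limit process by \textsc{Dawson}'s \textsc{Girsanov} formula \cite{Daw}, as is done for unbounded selection in \cite{ES}. The cumulant generating function is a classical tool for fitness waves; see \cite[Section 3]{YEC} and \cite{SY}. Weighting individuals by an approximate solution of the adjoint wave equation is an idea found in \cite{Hal,RS}.

Section \ref{model} presents the model and the results, and Section \ref{gen} expands the generator. Sections \ref{mom} to \ref{slow} treat the case where $\alpha_K$ is bounded. Section \ref{wave} treats the case $\alpha_K\to\infty$ and completes the proofs.

\section{A trait structured IBM}\label{model}

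\subsection{Parameters and assumptions of the model}

We use the model of \cite{CH}. The individuals have traits $x_1,\dots,x_K\in\R$, and the state at time $t$ is $\nu^K_t:=\frac1K\sum_i\delta_{x_i(t)}$. There are two kinds of events.
\begin{itemize}
\item \emph{Resampling.} For each ordered pair $(i,j)$, individual $i$ is replaced by a copy of individual $j$ at rate $b(x_i,x_j)/K$.
\item \emph{Mutation.} At rate $\theta(x_i)$, the trait $x_i$ becomes $x_i+\sigma_Kh$, where $h$ has law $m(x_i,\dd h)$.
\end{itemize}
We write $\LL$ for the generator of $\nu^K$. The fitness is $\Fit(y,x):=b(x,y)-b(y,x)$. We set $m_2(x):=\int h^2m(x,\dd h)$ and
\[
s(x):=\partial_1\Fit(x,x),\qquad b_0(x):=b(x,x),\qquad \beta(x):=\frac{\theta(x)}{b_0(x)},\qquad D(x):=\frac{\theta(x)m_2(x)}2 .
\]
For a probability measure $\nu$ on $\R$, let $z(\nu)$, $V(\nu)$ and $\Diam(\nu)$ be its mean, its variance and the diameter of its support. We write $\langle f,\nu\rangle:=\int f\dd\nu$.

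\medskip\noindent\textbf{Assumptions.} We refer to the following conditions as \textbf{(A)}.

\textbf{(A1)} The functions $b$ and $\theta$ are $C^2$ with bounded derivatives, and $0<\underline b\le b\le\overline b<\infty$, $0<\underline\theta\le\theta\le\overline\theta<\infty$.

\textbf{(A2)} Each law $m(x,\cdot)$ is centered and supported in a fixed interval $[-A_m,A_m]$. The function $m_2$ is \textsc{Lipschitz} and bounded away from $0$.

\textbf{(A3)} The initial state is deterministic, $z(\nu_0^K)=x_0$, and $\Diam(\nu^K_0)\le C^\star\min\{\sigma_KK^{3/4},\sigma_K^{1/2}\}$ for a constant $C^\star$.

\medskip
These conditions follow from those of \cite{CH}. Indeed, the bound $\langle(\id-x_0)^4,\nu_0^K\rangle\le CK^2\sigma_K^4$ assumed there gives $\Diam(\nu_0^K)\le2C^{1/4}\sigma_KK^{3/4}$, and $\sigma_KK^{3/4}=(\alpha_K\sigma_K)^{1/2}$.

\subsection{Main results}

The first theorem involves a function $\Psi$ which does not depend on the model. It is defined in Section \ref{fast} as the mean stationary variance of a \textsc{Fleming-Viot} process with linear selection. It is even and continuous, and
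\begin{equation}\label{Psi}
\Psi(0)=1,\qquad 0<\Psi(a)<1\quad\text{for all }a\ne0.
\end{equation}

\begin{Thm}\label{T1}
Assume {\rm\textbf{(A)}} and $\sigma_KK^{3/2}\to\alpha\in[0,\infty)$. Then, for all $T>0$, the mean trait $z(\nu^K_{t/K\sigma_K^2})$ converges in probability, uniformly on $[0,T]$, to the unique solution started at $x_0$ of
\begin{equation}\label{ODE1}
\dot y=\partial_1\Fit(y,y)\,\frac{\beta(y)m_2(y)}2\;\Psi\!\left(\alpha\,\frac{\partial_1\Fit(y,y)}{b(y,y)}\sqrt{\frac{\beta(y)m_2(y)}2}\right).
\end{equation}
For $\alpha=0$ this is the CEAD. Moreover, for some constant $C$, with probability tending to $1$,
\begin{equation}\label{supp}
\sup_{t\le T}\Diam\big(\nu^K_{t/K\sigma_K^2}\big)\le C\Big(\Diam(\nu^K_0)+\sigma_K\sqrt K\log\frac1{\sigma_K}\Big).
\end{equation}
\end{Thm}

\begin{Thm}\label{T2}
Assume {\rm\textbf{(A)}}, $K^{-3/2}\ll\sigma_K\ll1/\log K$ and $\partial_1\Fit(x_0,x_0)\neq0$. Set
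\[
v_K:=\Big(\sigma_K^4\log\big(K\sigma_K^{2/3}\big)\Big)^{1/3}.
\]
Let $y$ be the solution started at $x_0$ of
\begin{equation}\label{ODE2}
\dot y=\Big(6\,\partial_1\Fit(y,y)\,\theta(y)^2m_2(y)^2\Big)^{1/3}
\end{equation}
(real cube root), up to the first time $T^\star\in(0,\infty]$ at which $\partial_1\Fit(y,y)=0$. Then, for all $T<T^\star$, $z(\nu^K_{t/v_K})\to y_t$ and $\Diam(\nu^K_{t/v_K})\to0$ in probability, uniformly on $[0,T]$.
\end{Thm}

\begin{Cor}\label{iff}
Assume {\rm\textbf{(A)}}, $\sigma_K\to0$ and $\partial_1\Fit(x_0,x_0)\ne0$. The process $z(\nu^K_{t/K\sigma_K^2})$ converges to the solution of the CEAD if and only if $\sigma_KK^{3/2}\to0$. If $\sigma_KK^{3/2}\to\infty$, it converges to the constant $x_0$.
\end{Cor}

\begin{Cor}\label{asymp}
As $a\to\infty$, $\Psi(a)\sim(16\,a^{-2}\log a)^{1/3}$.
\end{Cor}

\begin{Rem}
{\rm (i)} Theorem \ref{T1} contains the main theorem of \cite{CH} and the conjecture stated there. The right-hand side of {\rm(\ref{supp})} is $o(1/K)$ as soon as $\sigma_K\ll K^{-7/4}$, so their support bound is recovered too. {\rm (ii)} All our statements hold along subsequences of $K$, with the same proofs.
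\end{Rem}

\subsection{Sketch and outline of the proof}\label{sketch}

\subsubsection{Slow-fast asymptotic analysis}

This paragraph is heuristic. The mean trait moves at speed about $s(z)V$. Without selection, the population forgets its shape in a time of order $K$, during which it spreads over a distance $\sigma_K\sqrt K$. The product of these two quantities is $\alpha_K$, which therefore measures the effect of selection on the shape. If $\alpha_K$ converges, the shape is a fast component which stabilises around a limit law, and averaging $V$ gives (\ref{ODE1}). If $\alpha_K\to\infty$, the speed is set by the few individuals at the front of the population.

\subsubsection{Difficulties encountered}

Under selection the moment equations are not closed. In \cite{CH} this is handled by a bound on the support, which costs a power of $K$. We replace moments by an exponential functional $\Xi$ adapted to the \textsc{Girsanov} weight of selection. The first-order selection terms cancel in $\LL\Xi$, so that $\Xi$ is a \textsc{Lyapunov} function whenever $\alpha_K$ is bounded.

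When $\alpha_K\to\infty$ there is no limit fast process to average. We bound the speed from above by a weighted integral of the derivative of the cumulant generating function. We bound it from below by a test function which changes sign. Its integral stays positive, and this forces the population to keep up with a moving frame. The two bounds give the same constant.

\subsubsection{Outline of the proof}

Proposition \ref{Lyap} gives the \textsc{Lyapunov} inequality. Lemma \ref{local} averages the variance over short time windows, and Lemma \ref{ident} proves (\ref{Psi}) through an exact identity. Theorem \ref{T1} follows in Section \ref{slow}. Theorem \ref{T2} combines a bound on the support (Lemma \ref{width}) with the two bounds on the speed (Lemmas \ref{upper} and \ref{lower}).

\subsubsection{Prospects}

Theorem \ref{T2} says nothing after $T^\star$, when evolutionary branching may occur. It also excludes $\sigma_K\asymp1/\log K$. There we expect the support to be macroscopic and the limit to be a free-boundary \textsc{Hamilton-Jacobi} equation, like the one obtained in \cite{CMMT} for branching populations. We do not have a closed formula for $\Psi$.

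\section{Infinitesimal generator approximation}\label{gen}

From now on we write $\sigma=\sigma_K$ and $b_{ij}=b(x_i,x_j)$, and $\E_i$ is the expectation over $h\sim m(x_i,\cdot)$. The letters $c,C$ denote positive constants independent of $K$. The symbols $O$ and $o$ are uniform over the states under consideration, and inequalities are asserted for $K$ large. The jump rate and the mutation steps are bounded, so \textsc{Dynkin}'s formula applies to every functional below, up to the stopping times that we use. The \emph{drift} and the \emph{bracket rate} of a process are the time derivatives of its compensator and of the bracket of its martingale part.

\begin{Lem}\label{basic}
Let $\nu=\frac1K\sum_i\delta_{x_i}$ have mean $z$, variance $V$ and diameter at most $W\le1$. Then
\begin{equation}\label{fit}
b_{ij}=b_0(z)+O(W),\qquad b_{ij}-b_{ji}=(s(z)+O(W))(x_j-x_i).
\end{equation}
For all real numbers $f_1,\dots,f_K$,
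\begin{equation}\label{sel}
\frac1K\sum_{i,j}b_{ij}(f_j-f_i)=\sum_jf_j\big(s(z)(x_j-z)+O(W^2)\big).
\end{equation}
The mean trait has drift $\LL z=(s(z)+O(W))V$ and bracket rate at most $C(V+\sigma^2)/K$.
\end{Lem}

\begin{proof}
We have $b_{ij}-b_{ji}=\int_{x_i}^{x_j}\partial_1\Fit(u,x_i)\dd u$, so (\ref{fit}) follows from \textbf{(A1)}. The left-hand side of (\ref{sel}) equals $\frac1K\sum_{i,j}(b_{ij}-b_{ji})f_j$, which gives (\ref{sel}). Mutations are centered, so $\LL z=\frac1{2K^2}\sum_{i,j}(b_{ij}-b_{ji})(x_j-x_i)$. The bracket rate is
\[
K^{-3}\sum_{i,j}b_{ij}(x_j-x_i)^2+\sigma^2K^{-2}\sum_i\theta(x_i)m_2(x_i).
\]
We conclude with $\sum_{i,j}(x_j-x_i)^2=2K^2V$.
\end{proof}

\section{Moments estimates}\label{mom}

In Sections \ref{mom} to \ref{slow}, the sequence $\alpha_K$ is bounded and \emph{time is measured in units of $K$}, so that the generator is $K\LL$. We set
\[
\rho:=\sigma\sqrt K=\alpha_K/K,\qquad u_i:=(x_i-z)/\rho,\qquad U:=V/\rho^2 .
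\]
Let $W=W_K$ be a sequence with $W=O(K^{-3/4})$. Then $KW^2\to0$ and $K^2W^3\to0$.

\subsection{An exponential functional}

For a constant $q_0>0$ fixed below, define
\[
\lambda(x):=\frac{\alpha_Ks(x)}{2b_0(x)},\quad q(x):=\sqrt{q_0^2+9\lambda(x)^2},\quad
\varphi(x):=\frac1\rho\int_0^x\lambda,\quad \varphi_\pm(x):=\frac1\rho\int_0^x(\lambda\pm q),
\]
and
\[
\Xi(\nu):=\langle e^{\varphi_+},\nu\rangle^{1/2}\,\langle e^{\varphi_-},\nu\rangle^{1/2}\,e^{-\langle\varphi,\nu\rangle}.
\]
The functions $\lambda$ and $q$ are bounded uniformly in $K$, and their derivatives are $O(\alpha_K)$. Hence $\varphi''$ and $\varphi_\pm''$ are $O(K)$. When no argument is written, $\lambda$ and $q$ are evaluated at $z(\nu)$. Put $\Theta(r):=\frac1K\sum_ie^{ru_i}$ and $\widetilde\Xi:=(\Theta(\lambda+q)\Theta(\lambda-q))^{1/2}$.

\begin{Lem}\label{Xi}
If $\Diam(\nu)\le2W$, then $\Xi=(1+o(1))\widetilde\Xi$ and
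\begin{equation}\label{Xib}
\Theta(2\lambda)\le\widetilde\Xi,\qquad \frac1K\sum_ie^{q_0|u_i|/3}\le2\widetilde\Xi,\qquad\widetilde\Xi\le e^{C\Diam(\nu)/\rho}.
\end{equation}
In particular, $U^2\le C\Xi$ and $3K\Xi\ge e^{q_0\Diam(\nu)/6\rho}$.
\end{Lem}

\begin{proof}
By \textsc{Taylor}'s formula,
\begin{equation}\label{lin}
\varphi_\pm(x_i)-\varphi_\pm(z)=(\lambda\pm q)u_i+O(KW^2).
\end{equation}
Since $\varphi=(\varphi_++\varphi_-)/2$ and $\sum_iu_i=0$, the first claim follows. By \textsc{Jensen}'s inequality, $\Theta\ge1$, and $\Theta(r')\le\Theta(r)^{1/2}$ whenever $r'/r\in[0,1/2]$. We have $\lambda+q\ge2q_0/3$ and $\lambda-q\le-2q_0/3$. One of $\lambda\pm q$ has the sign of $\lambda$ and modulus at least $4|\lambda|$. So $\Theta(2\lambda)$ and $\Theta(\pm q_0/3)$ are at most $\widetilde\Xi$. The other claims are immediate.
\end{proof}

\begin{Prop}\label{Lyap}
For a suitable $q_0$, we have $K\LL\Xi\le-c\,\Xi+C$ on $\{\Diam\le W\}$.
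\end{Prop}

\begin{proof}
Let $p_i^\pm:=e^{\varphi_\pm(x_i)}/\sum_je^{\varphi_\pm(x_j)}$ and $H:=K\sum_i(p_i^+-p_i^-)^2$.

\textit{Step 1. Resampling.} Put $\pi^\pm_{ij}:=p_j^\pm-p_i^\pm$, $\pi_{ij}:=(\pi^+_{ij}+\pi^-_{ij})/2$ and $d_{ij}:=(\varphi(x_j)-\varphi(x_i))/K$. Replacing $i$ by $j$ multiplies $\Xi$ by
\[
e^{-d_{ij}}\sqrt{(1+\pi_{ij}^+)(1+\pi_{ij}^-)}\le e^{-d_{ij}}\Big(1+\pi_{ij}-\frac1{16}(\pi^+_{ij}-\pi^-_{ij})^2\Big),
\]
where we used $\sqrt{A^2-B^2}\le A-B^2/4$ for $|B|\le A\le2$. Since $\varphi'/K=s/2b_0$, we have $d_{ij}=O(W)$, and (\ref{fit}) gives
\[
b_{ij}=\bar b_{ij}(1+d_{ij}+e_{ij}),\qquad \bar b_{ij}:=\frac{b_{ij}+b_{ji}}2,\qquad e_{ij}=-e_{ji}=O(W^2).
\]
Thus $b_{ij}e^{-d_{ij}}=\bar b_{ij}(1-d_{ij}^2/2+e_{ij}+O(W^3))$. The antisymmetric terms $\pi_{ij}$, $d_{ij}$ and $d_{ij}^2\pi_{ij}$ vanish when summed against $\bar b_{ij}$, and $\sum_{i,j}|\pi_{ij}|\le2K$. Therefore
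\[
\sum_{i,j}b_{ij}\big(e^{-d_{ij}}(1+\pi_{ij})-1\big)=-\frac12\sum_{i,j}\bar b_{ij}d_{ij}^2+O(KW^2+K^2W^3)\le-\underline b\lambda^2U+o(1).
\]
The last step uses $d_{ij}=\lambda(u_j-u_i)/K+O(W^2)$. Since $\sum_{i,j}(\pi_{ij}^+-\pi_{ij}^-)^2=2H$ and $e^{-d_{ij}}\ge1/2$, resampling contributes at most $-\underline b\lambda^2U-\underline bH/16+o(1)$ to $K\LL\Xi/\Xi$.

\textit{Step 2. Mutation.} A mutation of $i$ changes $\varphi_\pm(x_i)$ by $\Delta_\pm=(\lambda\pm q)(x_i)h/\sqrt K+O(K^{-2})$. It multiplies $\Xi$ by at most
\[
e^{-(\Delta_++\Delta_-)/2K}\Big(1+\frac12\sum_\pm p_i^\pm(e^{\Delta_\pm}-1)\Big).
\]
As $h$ is centered, the expectation of this factor is at most
\[
1+O(K^{-3})+(p_i^++p_i^-)\big(2A_m^2q(x_i)^2/K+O(K^{-2})\big).
\]
Multiply by the rate $K\theta(x_i)$ and sum over $i$. With $C_0:=4\overline\theta A_m^2$, we obtain
\begin{equation}\label{drift}
\frac{K\LL\Xi}\Xi\le C_0q^2-\underline b\Big(\lambda^2U+\frac H{16}\Big)+o(1).
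\end{equation}

\textit{Step 3. Conclusion.} Let $G:=K\sum_i\big((p_i^+)^2+(p_i^-)^2\big)$, so that $G\ge2$. By (\ref{lin}) and (\ref{Xib}),
\[
K\sum_ip_i^+p_i^-=(1+o(1))\Theta(2\lambda)/\widetilde\Xi^2\le2/\widetilde\Xi .
\]
Hence $H\ge G/2\ge1$ when $\widetilde\Xi\ge4$. By convexity, $\log\Theta(r)\le r\Theta'(r)/\Theta(r)$. Apply this at $r=\lambda\pm q$, where $|r|\le4q/3$. The \textsc{Cauchy-Schwarz} inequality and (\ref{lin}) then give $\log\widetilde\Xi\le q\sqrt{UG}$. So, when $\widetilde\Xi\ge4$,
\[
\lambda^2U+\frac H{16}\ge\max\Big\{\frac1{16},\ \lambda^2U+\frac G{32}\Big\}\ge\max\Big\{\frac1{16},\ \frac{|\lambda|}{3q}\log\widetilde\Xi\Big\}.
\]
Choose $q_0$ such that $10C_0q_0^2=\underline b/32$. If $|\lambda|\le q_0$, the right-hand side of (\ref{drift}) is at most $-\underline b/32+o(1)$. If $|\lambda|>q_0$, then $|\lambda|/q\ge1/4$, and it is at most $C-\frac{\underline b}{12}\log\widetilde\Xi$. In both cases it is at most $-c$ once $\Xi$ exceeds a constant. It is always at most $C$, and the result follows.
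\end{proof}

\subsection{Support concentration property}

We call $W$ \emph{admissible} if $\frac{24}{q_0}\rho\log\frac1\sigma\le W=O(K^{-3/4})$. Let $\tau$ be the first time at which the diameter exceeds $W$, and let $\Xi_t$ be the value of $\Xi$ at time $t$.

\begin{Cor}\label{cons}
If $W$ is admissible, then, from any state of diameter at most $W$,
\begin{gather}
\E(\Xi_t\II_{t<\tau})\le\Xi_0e^{-ct}+C,\qquad \P\Big(\sup_{r\le t\wedge\tau}\Xi_r\ge R\Big)\le\frac{\Xi_0+Ct}R,\label{EXi}\\
\P(\tau\le t)\le3K(\Xi_0+Ct)\,e^{-q_0W/6\rho}\le3K(\Xi_0+Ct)\,\sigma^4.\label{Ptau}
\end{gather}
\end{Cor}

\begin{proof}
For (\ref{EXi}), apply Proposition \ref{Lyap} and \textsc{Dynkin}'s formula to $e^{ct}\Xi_t$ and to $\Xi_t$. At time $\tau$ the diameter lies in $(W,2W]$, so (\ref{Ptau}) follows from (\ref{EXi}) and Lemma \ref{Xi}.
\end{proof}

\section{Characterisation of the limit fast component}\label{fast}

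Let $a\in\R$. Consider a continuous process $X$ with values in the probability measures on $\R$, whose second moment is a.s.\ locally bounded in time. We say that $X$ solves $\mathrm{MP}(a)$ if, for every smooth $f$ which is bounded together with all its derivatives,
\[
M^f_t:=\langle f,X_t\rangle-\langle f,X_0\rangle-\int_0^t\big(\langle f'',X_r\rangle+a\Cov_{X_r}(\id,f)\big)\dd r
\]
is a continuous local martingale with bracket $2\int_0^t\Var_{X_r}(f)\dd r$. By truncation, this also holds for $f=\id$. Let $\widehat X_t$ be $X_t$ translated by $-z(X_t)$. A law $\pi$ on centered measures is \emph{$a$-stationary} if $\mathrm{MP}(a)$ has a solution such that $X_0$ and every $\widehat X_t$ have law $\pi$.

\begin{Prop}\label{FV}
For each $a\in\R$ there is a unique $a$-stationary law $\pi_a$. The function $\Psi(a):=\int V(\mu)\,\pi_a(\dd\mu)$ is even and continuous, and it satisfies {\rm(\ref{Psi})}.
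\end{Prop}

The three subsections below prove this proposition.

\subsection{Uniqueness of the stationary law}

We use the following facts about the neutral process. The problem $\mathrm{MP}(0)$ has a unique solution $\P^0_\mu$ for each initial measure $\mu$ with a finite second moment (see \cite{Daw,CH2}). In the look-down construction \cite{DK}, $X_t$ is the empirical measure of an infinite exchangeable sequence of Brownian particles. Their genealogy is \textsc{Kingman}'s coalescent, and the genealogy, the Brownian increments and the initial traits are independent. This has two consequences. First, two particles have different traits at time $1$, so $X_1$ has a.s.\ no atom. Second, with positive probability all particles at time $1$ descend from one particle at time $0$, and on this event $\widehat X_1$ does not depend on the initial traits. So there is a nonzero measure $\varpi$ such that
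\begin{equation}\label{minor}
\P^0_\mu(\widehat X_1\in\cdot\,)\ge\varpi\qquad\text{for all }\mu .
\end{equation}

\begin{Lem}\label{uniq}
There is at most one $a$-stationary law, and it is carried by measures without atoms.
\end{Lem}

\begin{proof}
\textit{Step 1. Girsanov's formula.} Let $X$ solve $\mathrm{MP}(a)$ with initial law $\pi$, and set
\[
Z_t:=\exp\Big(\frac a2\big(z(X_t)-z(X_0)\big)-\frac{a^2}4\int_0^tV(X_r)\dd r\Big).
\]
Then $1/Z$ is the stochastic exponential of $-\frac a2M^{\id}$. It is a true martingale up to the time $\varsigma_n$ at which $\int_0^tV(X_r)\dd r$ reaches $n$. Since $\langle M^{\id},M^f\rangle=2\int\Cov(\id,f)$, this change of measure removes the selection term. By uniqueness for $\mathrm{MP}(0)$, the new law coincides up to $\varsigma_n$ with $\P^0_\pi:=\int\P^0_\mu\,\pi(\dd\mu)$. Now $\varsigma_n\to\infty$ a.s.\ under both laws. Hence the law of $X$ on $[0,1]$ has the positive density $Z_1$ with respect to $\P^0_\pi$. In particular $X_1$ has no atom.

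\textit{Step 2. Uniqueness.} Let $Q(\mu,\cdot):=\E^0_\mu(Z_1;\widehat X_1\in\cdot\,)$. By Step 1, an $a$-stationary law $\pi$ satisfies $\pi Q=\pi$, and $Q(\mu,\cdot)$ has mass $1$ for $\pi$-a.e.\ $\mu$. Let $\pi\ne\pi'$ be two such laws. Then $(\pi\wedge\pi')Q\le\pi\wedge\pi'$, with equality because the masses agree. So $\pi-\pi\wedge\pi'$ and $\pi'-\pi\wedge\pi'$ are nonzero, $Q$-invariant and mutually singular. But (\ref{minor}) and $Z_1>0$ show that $\varpi$ is absolutely continuous with respect to both. This is a contradiction.
\end{proof}

\subsection{Local averaging}

Let $T_K:=K^{1/8}$. When $\alpha_K\to\alpha<\infty$, put
\[
a(y):=\alpha\,\frac{s(y)}{b_0(y)}\sqrt{\frac{D(y)}{b_0(y)}},\qquad \VV(y):=\frac{D(y)}{b_0(y)}\Psi(a(y)).
\]
Equation (\ref{ODE1}) then reads $\dot y=s(y)\VV(y)$.

\begin{Lem}\label{local}
Let $\alpha_K\to\alpha<\infty$ and let $W$ be admissible. Consider initial states with diameter at most $W$, with $\Xi_0$ bounded, and whose means converge to $y$. Then an $a(y)$-stationary law exists, and
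\[
\frac1{T_K}\,\E\int_0^{T_K\wedge\tau}U_t\,\dd t\longrightarrow\VV(y).
\]
Under this law, $\langle e^{a(y)\id},\mu\rangle$ and all polynomial moments of $\mu$ are integrable.
\end{Lem}

\begin{proof}
\textit{Step 1. Semimartingale decomposition.} By Corollary \ref{cons}, $\P(\tau\le2T_K)\to0$ and $\E(\Xi_t\II_{t<\tau})\le C$. Before $\tau$, the mean trait has drift $O(KW^2)$ and bracket rate $O(W^2)$, by Lemma \ref{basic}. It therefore converges to $y$ in probability, uniformly on $[0,2T_K\wedge\tau]$.

Let $S$ be independent and uniform on $[0,T_K]$. Define
\[
Y^K_t:=\frac1K\sum_i\delta_{(x_i(S+t)-z_S)/\rho},
\]
stopped when $S+t$ reaches $\tau$; on $\{S\ge\tau\}$ put $Y^K\equiv\delta_0$. Let $f$ be a test function. By (\ref{sel}) and \textsc{Taylor}'s formula, before stopping, $\langle f,Y^K\rangle$ has
\[
\text{drift }\ D(z)\langle f'',Y^K\rangle+\alpha_Ks(z)\Cov_{Y^K}(\id,f)+o(1),\qquad\text{bracket rate }\ 2b_0(z)\Var_{Y^K}(f)+o(1),
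\]
and jumps of size $O(1/K)$.

\textit{Step 2. Tightness.} These drifts and bracket rates are $O(1+U)$, and so are those of the mean of $Y^K$. Moreover $\E(U_t^2\II_{t<\tau})\le C$. By \textsc{Aldous}' criterion, all these real processes are tight. Together with (\ref{Xib}) and (\ref{EXi}), this shows that $\sup_{t\le t_0}\langle e^{q_0|\id|/3},Y_t^K\rangle$ is tight for each $t_0$. This is a compact containment condition, so $Y^K$ is tight by \cite[Theorem 3.9.1]{EK}, and its limit points are continuous.

\textit{Step 3. Identification.} Polynomial moments are weakly continuous on sets of measures with a bounded exponential moment. The bound on $U^2$ gives the required uniform integrability. So each limit point $Y$ solves the martingale problem of Step 1, with $z=y$, $\alpha_K=\alpha$ and no error terms. The laws of $S$ and $S+t$ are at total variation distance at most $t/T_K$. Hence $\widehat Y_t$ has the law of $Y_0$ for each $t$.

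Let $X_t$ be the image of $Y_{t/b_0(y)}$ under multiplication by $\sqrt{b_0(y)/D(y)}$. Then $X$ solves $\mathrm{MP}(a(y))$, and the law of $X_0$ is $a(y)$-stationary. By Lemma \ref{uniq}, this law does not depend on the limit point. The average in the statement equals $\E V(Y^K_0)$, which converges to $\E V(Y_0)=\VV(y)$. The last assertion follows from (\ref{Xib}) and \textsc{Fatou}'s lemma, because $2\lambda\sqrt{D(y)/b_0(y)}\to a(y)$.
\end{proof}

Consider the \emph{reference model} $b(x,y)=1+\frac12\sin(y-x)$, $\theta=1$, with a fixed mutation law of variance $2$ and a monomorphic initial state at $0$. Here $s=b_0=D=1$ and $a(y)=\alpha$. Lemma \ref{local} with $W=K^{-3/4}$ gives the existence of $\pi_a$ for every $a\ge0$. Reflection gives it for $a<0$ and shows that $\Psi$ is even.

Let $a_n\to a$ in $[0,\infty)$. By Lemma \ref{local} we can choose $K_n\uparrow\infty$ and $\alpha_{K_n}$ within $1/n$ of $a_n$, such that the average in that lemma is within $1/n$ of $\Psi(a_n)$. Along $(K_n)$, the same lemma shows that these averages converge to $\Psi(a)$. So $\Psi$ is continuous.

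\subsection{Selection strictly reduces the variance}

\begin{Lem}\label{ident}
We have $\Psi(0)=1$. For $a\ne0$, put $\lambda=a/2$ and $g_\mu:=e^{\lambda\id}/\langle e^{\lambda\id},\mu\rangle$. Then
\[
\Psi(a)=1-\frac1{\lambda^2}\int\Var_\mu(g_\mu-\lambda\id)\,\pi_a(\dd\mu)\in(0,1).
\]
\end{Lem}

\begin{proof}
Let $X$ be the solution started from $\pi_a$. The integrability in Lemma \ref{local} allows us to extend $\mathrm{MP}(a)$, by truncation, to $f=\id^2$ and $f=e^{\lambda\id}$. If $a=0$, \textsc{It\^o}'s formula shows that $V(X_t)$ has drift $2-2V(X_t)$ and a square integrable martingale part. Stationarity gives $\Psi(0)=1$.

If $a\neq0$, the process $\log\langle e^{\lambda\id},\widehat X_t\rangle=\log\langle e^{\lambda\id},X_t\rangle-\lambda z(X_t)$ has drift
\[
\lambda^2+a\Cov(\id,g)-\Var(g)-a\lambda V=\lambda^2-\lambda^2V-\Var(g-\lambda\id)
\]
and bracket rate $2\Var(g-\lambda\id)$, all computed under $X_t$. The process and these quantities are integrable, because $\Var_\mu(g_\mu)\le\langle e^{a\id},\mu\rangle$ for centered $\mu$. By stationarity the mean drift is zero, which is the stated identity. Finally, $g_\mu-\lambda\id$ is strictly convex and $\mu$ has no atom. So $\Var_\mu(g_\mu-\lambda\id)>0$ and $V(\mu)>0$ for $\pi_a$-a.e.\ $\mu$.
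\end{proof}

\section{Characterisation of the limiting values of the slow component}\label{slow}

\begin{proof}[Proof of Theorem \ref{T1}]
Put $\eps_K:=K^2\sigma^2=\alpha_K^2/K$. In our time unit, the horizon of the theorem is $T/\eps_K$. Let $z_t$ be the mean trait stopped at $\tau$.

\textit{Step 1. Support and initial layer.} Take $W:=C_1(\Diam(\nu_0^K)+\rho\log\frac1\sigma)$. For $C_1$ large, $W$ is admissible by \textbf{(A3)}, and (\ref{Xib}) and (\ref{Ptau}) give $\P(\tau\le2T/\eps_K)\to0$. This proves (\ref{supp}).

By \textbf{(A3)}, $\Xi_0\le2e^{CK^{1/4}}$. With $t_0:=K^{1/3}$, (\ref{EXi}) yields
\begin{equation}\label{unif}
\E(\Xi_t\II_{t<\tau})+\E(U_t^2\II_{t<\tau})\le C\qquad\text{for all }t\ge t_0 .
\end{equation}
Before $\tau$, the process $z$ has drift $\eps_K(s(z)+O(W))U=O(KW^2)$. Its bracket rate is $O(\eps_K(1+U)/K)$, which is also $O(W^2)$. So its martingale part $M$ satisfies
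\[
\E\sup_{t\le 2T/\eps_K}M_t^2\le C(W^2t_0+1/K)\longrightarrow0 .
\]
Since $KW^2t_0\to0$, the largest oscillation of $z$ over a subinterval of $[0,2T/\eps_K]$ of length at most $t_0$ tends to $0$ in $L^2$. Note also that $\eps_Kt_0\to0$, and that $\E\sup_{t\le2T/\eps_K}|z_t|\le C$ by (\ref{unif}).

\textit{Step 2. Averaging.} Let $t_k:=t_0+kT_K$ for $k\le n_K:=\lceil T/\eps_KT_K\rceil$, and
\[
I_k:=\frac1{T_K}\int_{t_k\wedge\tau}^{t_{k+1}\wedge\tau}U_t\,\dd t .
\]
By (\ref{unif}), $\E I_k^2\le C$. By Step 1 and the \textsc{Cauchy-Schwarz} inequality,
\[
\max_{n\le n_K}\Big|z_{t_n}-x_0-\eps_KT_K\sum_{k<n}s(z_{t_k})I_k\Big|\longrightarrow0\quad\text{in }L^1 .
\]
By \textsc{Doob}'s inequality, replacing $I_k$ by $\E(I_k\mid\FF_{t_k})$ creates an error whose second moment is $O(\eps_KT_K)=o(1)$.

Fix $R$. By Lemma \ref{local}, compactness and the continuity of $\VV$, the difference $\E(I_k\mid\FF_{t_k})-\VV(z_{t_k})$ tends to $0$ uniformly on the events $\{t_k<\tau,\ \Xi_{t_k}\le R,\ |z_{t_k}|\le R\}$. The rest of $\{t_k<\tau\}$ has probability at most $C/R$, so it contributes at most $C/\sqrt R$ to the $L^1$ norm of this difference. Letting $K\to\infty$ and then $R\to\infty$, we may replace $I_k$ by $\VV(z_{t_k})\II_{t_k<\tau}$. With Step 1, we get
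\[
\sup_{t\le T}\Big|z_{t/\eps_K}-x_0-\int_0^t(s\VV)(z_{r/\eps_K})\dd r\Big|\longrightarrow0\quad\text{in probability.}
\]

\textit{Step 3. Conclusion.} The function $s\VV$ is bounded and continuous, so the processes $z_{\cdot/\eps_K}$ are tight and their limit points solve (\ref{ODE1}). By (\ref{Psi}), $s\VV$ vanishes only at the zeros $y^\star$ of $s$, and $|s\VV|(y)\le C|y-y^\star|$. A solution therefore cannot reach or leave such a zero. Between zeros it is unique, by separation of variables.
\end{proof}

\section{The travelling wave regime}\label{wave}

We return to the original time unit and work under the assumptions of Theorem \ref{T2}. By reflection we may assume $s(x_0)>0$. Fix $T<T^\star$ and a compact interval $J$ on which $s>0$ and whose interior contains $y([0,T])$. Set
\[
\ell:=\log(K\sigma^{2/3}),\qquad w:=(\sigma\ell)^{2/3},\qquad W:=R\big(\sigma^{1/2}+(\sigma\log K)^{2/3}\big),
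\]
where the constant $R\ge\max\{1,C^\star\}$ is chosen in Lemma \ref{width}. Then $\ell\to\infty$, $\ell\le\log K$, $v_K=w^2/\ell\ge K^{-2}$, and
\begin{equation}\label{scales}
w\le W\to0,\qquad KW\ge K^{1/4},\qquad W^2=o(w).
\end{equation}
The last relation amounts to $\sigma(\log K)^2/\ell\to0$. This is clear if $\sigma\le K^{-3/4}$, and otherwise $\ell\ge\frac12\log K$.

In this section, $\tau$ is the first time at which the mean leaves $J$ or the diameter exceeds $2W$. By Lemma \ref{basic}, $\LL z\ge\frac12s(z)V\ge0$ before $\tau$.

\subsection{Support concentration property}

\begin{Lem}\label{width}
If $R$ is large enough, $\P(\tau\le T/v_K,\ \Diam(\nu^K_\tau)>2W)\to0$.
\end{Lem}

\begin{proof}
Let $t_1:=B\log K/W$ for a constant $B$, and start from a state supported in $[x_-,x_-+W]$. We show that, outside an event of probability $O(K^{-4})$, the diameter stays below $2W$ up to $t_1\wedge\tau$, and is at most $W$ at time $t_1$ if $t_1<\tau$. There are $O(K^2)$ such time intervals, so the lemma follows by iteration. The constants $c,C$ in this proof do not depend on $B$ or $R$.

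\textit{Step 1. Displacement of the lineages.} Let $y_i$ be the trait of individual $i$ minus that of its ancestor at time $0$. Let $\lambda:=\sqrt W/\sigma$ and $S:=\sum_i\cosh(\lambda y_i)$. By (\ref{sel}) and \textsc{Taylor}'s formula, the drift of $S$ is at most $C(W+\lambda^2\sigma^2)S=2CWS$. So the probability that $\max_i|y_i|$ reaches $W/20$ by time $t_1\wedge\tau$ is at most
\[
2Ke^{2CWt_1-\lambda W/20}\le2K^{1+2CB-R^{3/2}/20}.
\]
In Steps 2 and 3 we stop the process when this happens, or at $\tau$.

Let $P$ be the number of descendants of the individuals initially in $[x_-+\frac23W,x_-+W]$. Define $Q$ likewise for $[x_-,x_-+\frac13W]$. Let $\varsigma$ be the first time at which $z\ge x_-+W/2$.

\textit{Step 2. The upper class before $\varsigma$.} Before $\varsigma$, the individuals counted by $P$ are at least $W/9$ ahead of the mean. By Lemma \ref{basic}, the birth and death rates $\mathsf b,\mathsf d$ of $P$ satisfy
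\[
\mathsf b-\mathsf d\ge c_1WP,\qquad \mathsf b+\mathsf d\le2\overline bP,\qquad\mathsf b\le(1+C_1W)\mathsf d,\qquad\mathsf d\ge\underline bP(K-P)/K
\]
for some constants $c_1,C_1>0$. Let $p_0:=\max\{1,4\overline b/c_1\}$ and $\gamma_0:=C_1+1$. Define $h_1(P):=1-e^{-\gamma_0WP}$ and $h_2(P):=p_0/(WP)$. If $WP\le2p_0$, then $P\le K/2$, and $h_1$ has drift
\[
e^{-\gamma_0WP}(1-e^{-\gamma_0W})(\mathsf b-e^{\gamma_0W}\mathsf d)\le-cW^2P\le-c'Wh_1 .
\]
If $WP\ge p_0$, then $h_2$ has drift
\[
h_2\,\frac{\mathsf b+\mathsf d-(\mathsf b-\mathsf d)P}{P^2-1}\le-\frac{c_1}2Wh_2 .
\]
The minimum $h:=h_1\wedge h_2$ equals $h_1$ for $WP\le p_0$ and $h_2$ for $WP\ge2p_0$. Hence its drift is at most $-cWh$. Also $h\le1$, and $h\ge1/K$ when $P\ge1$. So the probability that the process is not stopped by time $t_1/2$, that $\varsigma>t_1/2$ and that $P_{t_1/2}>0$ is at most $K^{1-cB/2}$.

\textit{Step 3. The lower class after $\varsigma$.} Let $\lambda':=200\log K/W$, so that $\lambda'=o(K)$. By Lemma \ref{basic},
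\[
e^{\lambda'z}\LL e^{-\lambda'z}\le-c\lambda'V+C\lambda'^2(V+\sigma^2)/K\le C\lambda'^2\sigma^2/K=o(1/t_1).
\]
So the probability that $z$ falls below $x_-+\frac9{20}W$ between $\varsigma$ and $t_1$ is at most $2e^{-\lambda'W/20}=2K^{-10}$. As long as it does not, the individuals counted by $Q$ are at least $W/15$ behind the mean, and $Q$ has drift at most $-cWQ$ by (\ref{sel}). Thus the probability that the process is not stopped by time $t_1$, that $\varsigma\le t_1/2$ and that $Q_{t_1}>0$ is at most $2K^{-10}+K^{1-cB/2}$.

\textit{Step 4. Conclusion.} Choose $B$ and then $R$ so large that all these probabilities are $O(K^{-4})$. Outside these events the diameter stays below $\frac{11}{10}W$. If $t_1<\tau$, one of the two classes is extinct at time $t_1$, and the diameter is then at most $\frac23W+\frac1{10}W$.
\end{proof}

\subsection{Upper bound on the speed}

For $\gamma>0$ and $\eps\in(0,1)$, let
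\[
f_{\gamma,\eps}(z):=2\,\frac{2+\eps}{3+\eps}\,\gamma D(z)+(2+\eps)2^\eps\,\frac{s(z)}{\gamma^2}.
\]

\begin{Lem}\label{upper}
Fix $\eps\in(0,1)$ and let $\gamma$ range over a compact subset of $(0,\infty)$. There is a functional $\Phi=\Phi_{K,\gamma,\eps}$ such that, uniformly in $\gamma$, we have $\Phi=z+o(1)$ up to and including time $\tau$, and $\LL\Phi\le v_K(f_{\gamma,\eps}(z)+o(1))$ before $\tau$.
\end{Lem}

\begin{proof}
Write $s,D,b_0$ for the values at $z$. Let $\Lambda:=\gamma\ell/w$, so that
\[
\sigma^2\Lambda^2=\gamma^2w,\qquad\sigma^2\Lambda=\gamma v_K,\qquad w/\Lambda=v_K/\gamma,\qquad\ell/\Lambda^2=v_K/\gamma^2 .
\]
Put $F(\lambda):=\log\langle e^{\lambda\id},\nu\rangle$ and $p_i=p_i(\lambda):=e^{\lambda x_i}/\sum_je^{\lambda x_j}$.

\textit{Step 1. Drift of $F$.} We have
\[
\LL F(\lambda)=\frac1K\sum_{i,j}b_{ij}\log(1+p_j-p_i)+\sum_i\theta(x_i)\E_i\log\big(1+p_i(e^{\lambda\sigma h}-1)\big).
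\]
Write $\log(1+u)=u-\kappa(u)$, where $\kappa\ge0$, and define
\[
r(\lambda):=\frac{b_0}K\sum_{i,j}\kappa(p_j-p_i)=-\frac{b_0}{2K}\sum_{i,j}\log\big(1-(p_j-p_i)^2\big)=b_0\Big(\sum_ip_i^2-\frac1K\Big)+\tilde r(\lambda).
\]
Here $\tilde r=\frac{b_0}{2K}\sum_{i,j}\sum_{n\ge2}(p_j-p_i)^{2n}/n$ is a nonnegative, symmetric and convex function of $p$. For each $k$, the sum of the $k$ largest weights $p_i(\lambda)$ is nondecreasing in $\lambda\ge0$. So $p(\lambda)$ increases in the majorization order, and $\tilde r$ is nondecreasing. Furthermore, $\sum_ip_i^2=e^{\Gamma(\lambda)}/K$, where $\Gamma(\lambda):=F(2\lambda)-2F(\lambda)$ is nondecreasing and $\Gamma(0)=0$. Therefore
\begin{equation}\label{rprime}
r'\ge\frac{b_0}K\,e^\Gamma\,\Gamma'\ge0 .
\end{equation}
By Lemma \ref{basic}, the resampling term of $\LL F(\lambda)$ is $s(F'(\lambda)-z)+O(W^2)-(1+O(W))r(\lambda)$. For $\lambda\in[0,\Lambda]$, the mutation term is $D\sigma^2\lambda^2+o(w)+O(w\sum_ip_i^2)$. By (\ref{scales}), uniformly in $\lambda\in[0,\Lambda]$,
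\begin{equation}\label{LF}
\LL F(\lambda)=D\sigma^2\lambda^2+s(F'(\lambda)-z)-r(\lambda)+O(W)\,r(\Lambda)+o(w).
\end{equation}

\textit{Step 2. The functional.} Let $\omega(\lambda):=(2+\eps)\lambda^{1+\eps}/\Lambda^{2+\eps}$, which is a probability density on $[0,\Lambda]$, and
\[
\Phi_0:=\int_0^\Lambda\omega F'\,\dd\lambda=\omega(\Lambda)F(\Lambda)-\int_0^\Lambda\omega'F\,\dd\lambda .
\]
Insert (\ref{LF}) in the second expression and integrate the main terms by parts. For some constant $C_2$,
\begin{equation}\label{LPhi}
\LL\Phi_0\le2\,\frac{2+\eps}{3+\eps}\,\gamma Dv_K+\int_0^\Lambda\omega\,(sF''-r')\,\dd\lambda+C_2\frac W\Lambda r(\Lambda)+o(v_K).
\end{equation}
Set $\Phi:=\Phi_0+2C_2WF(\Lambda)/\Lambda$. By (\ref{LF}), $\LL F(\Lambda)\le CW-r(\Lambda)/2$. So the added term cancels the term in $r(\Lambda)$ in (\ref{LPhi}), at a cost $CW^2/\Lambda=o(v_K)$. Both $\Phi_0$ and $F(\Lambda)/\Lambda$ lie in the convex hull of the support, so $\Phi=z+O(W)$.

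\textit{Step 3. The integral in (\ref{LPhi}).} Write $t:=\lambda/\Lambda$. Since $\Gamma'(\lambda)=2\int_\lambda^{2\lambda}F''$ and $F''\ge0$, \textsc{Fubini}'s theorem gives
\[
\int_0^\Lambda t^\eps\,\Gamma'\,\dd\lambda\ge2^{-\eps}\int_0^\Lambda t^\eps\lambda F''\,\dd\lambda .
\]
Let $N:=2^\eps sK/(b_0\Lambda)$. By (\ref{rprime}),
\[
\int_0^\Lambda\omega\,(sF''-r')\,\dd\lambda\le\frac{(2+\eps)2^\eps s}{\Lambda^2}\int_0^\Lambda t^\eps\Big(1-\frac{te^\Gamma}N\Big)\Gamma'\,\dd\lambda .
\]
The factor $t^\eps(1-te^\Gamma/N)$ is positive only if $t<Ne^{-\Gamma}$, so it is at most $\min\{1,Ne^{-\Gamma}\}^\eps$. Taking $\Gamma$ as the variable, the last integral is at most $\log N+1/\eps$. Finally $N\asymp e^\ell\ell^{-1/3}$, so $\log N+1/\eps=\ell(1+o(1))$. The lemma follows from $\ell/\Lambda^2=v_K/\gamma^2$.
\end{proof}

\subsection{Lower bound on the speed}

Fix $\gamma\in(0,3^{1/3})$. We first construct the test function.

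\begin{Lem}\label{test}
There are $\eta>0$ and smooth nondecreasing functions $\phi_1,\phi_2:\R\to[\eta,1-\eta]$ with the following properties. They are constant on $(-\infty,-1]$ and on $[\gamma^2+1,\infty)$, and $\phi_1\ge\phi_2+\eta$ on the latter interval. For $\ell$ large, the functions $\psi_k:=e^{\ell\phi_k}$ and $H_k(\xi):=\phi_k'(\xi)^2-2\gamma\phi_k'(\xi)+\xi$ satisfy
\begin{equation}\label{sub}
H_1\psi_1-H_2\psi_2\ge\frac\eta2(\psi_1+\psi_2)\qquad\text{on }\R .
\end{equation}
\end{Lem}

\begin{proof}
Let $\eps>0$ be small, $\xi_-:=\gamma^2-3\eps$ and $\xi_+:=\gamma^2-\eps$. Define the continuous function $\phi_2'$ by
\[
\phi_2'(\xi):=\gamma-\sqrt{\gamma^2-\eps-\xi}\quad\text{on }[-\eps,\xi_+],
\]
linear on $[\xi_+,\gamma^2]$ and zero outside $[-\eps,\gamma^2]$. Then $H_2\le-\eps$ on $(-\infty,\xi_+]$, and $\int\phi_2'=\gamma^3/3+O(\eps)$.

Choose a continuous $\phi_1'$ with $\phi_2'\le\phi_1'\le\gamma+1$, equal to $\gamma+1$ on $[\xi_-,\gamma^2+\eps]$ and to $\phi_2'$ outside $[\gamma^2-4\eps,\gamma^2+2\eps]$. Since $H_1=(\phi_1'-\gamma)^2+\xi-\gamma^2$, we have $H_1\ge\eps$ on $[\xi_-,\infty)$. Normalise so that $\phi_1=\phi_2$ at $\gamma^2-2\eps$. Then $\phi_1\le\phi_2-\eps$ on $(-\infty,\xi_-]$ and $\phi_1\ge\phi_2+\eps$ on $[\xi_+,\infty)$.

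The ranges of $\phi_1$ and $\phi_2$ lie in an interval of length $\gamma^3/3+O(\eps)<1$. After adding a common constant and mollifying, both functions take values in $[\eta,1-\eta]$, and the four inequalities above hold with some $\eta>0$ in place of $\eps$.

Inequality (\ref{sub}) is then clear on $[\xi_-,\xi_+]$. On $(-\infty,\xi_-]$ we have $|H_1|\le C|H_2|$ and $\psi_1\le e^{-\eta\ell}\psi_2$. So the left-hand side of (\ref{sub}) is at least $\eta(1-Ce^{-\eta\ell})\psi_2$, which suffices. The argument on $[\xi_+,\infty)$ is symmetric.
\end{proof}

For an initial state with mean $z_0\in J$, define units of space and time by
\[
\xx:=\Big(\frac{D(z_0)\sigma^2\ell^2}{s(z_0)}\Big)^{1/3}\asymp w,\qquad\ts:=\frac\ell{s(z_0)\xx}.
\]
They satisfy
\begin{equation}\label{units}
\frac{D(z_0)\sigma^2\ts}{\xx^2}=\frac1\ell,\qquad\frac{\ts}K\asymp\ell^{1/3}e^{-\ell},\qquad\frac\xx\ts=\big(s(z_0)D(z_0)^2\big)^{1/3}v_K .
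\end{equation}
Let $\hat z_t:=z_0+\int_0^{t\wedge\tau}\LL z(\nu^K_r)\dd r$. This process is nondecreasing.

\begin{Lem}\label{lower}
Fix $A_0\ge2$. Uniformly in $A\in[2,A_0]$ and over initial states with mean in $J$ and diameter at most $2W$,
\[
\P\big(\tau>A\ts,\ \hat z_{A\ts}-z_0<(2\gamma A-15)\xx\big)\longrightarrow0 .
\]
\end{Lem}

\begin{proof}
In this proof time is measured in units of $\ts$. Let $\varsigma$ be the first time at which $\tau$ occurs, or $\hat z-z_0$ reaches $2\gamma A\xx$, or $|z-\hat z|$ exceeds $\xx$. By Lemma \ref{basic} and $V\le C\LL z$, the bracket of $z-\hat z$ at time $\varsigma\wedge A$ is at most $C(\xx+\sigma^2\ts)/K$. This is $o(\xx^2)$, since $K\xx\to\infty$. So the third alternative has vanishing probability, and it suffices to work on $\{\varsigma>A\}$. All processes below are stopped at $\varsigma$.

\textit{Step 1. The moving frame.} While $V>\xx^2$, the process $\hat z/\xx$ increases at rate at least $\ell/4$. So, on $\{\varsigma>A\}$, the first time $t_*$ at which $V\le\xx^2$ satisfies $t_*\le1$. For $t\ge t_*$, set
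\[
\xi_i(t):=\frac{x_i(t)-z_{t_*}}\xx+\gamma^2+3-2\gamma(t-t_*).
\]
Let $\langle\cdot\rangle$ denote the average over the points $\xi_i$, and define
\[
\bar\xi:=\langle\id\rangle,\qquad\zeta:=\langle\psi_1-\psi_2\rangle,\qquad\Omega:=\langle\psi_1+\psi_2\rangle .
\]
Before $\varsigma\wedge A$ we have $|\bar\xi|\le C$, $\Omega\ge e^{\eta\ell}$ and $\zeta\le e^\ell$. At time $t_*$, \textsc{Chebyshev}'s inequality shows that at least three quarters of the $\xi_i$ are at least $\gamma^2+1$. Hence
\[
\zeta_{t_*}\ge\tfrac34e^{\ell\max\phi_1}-e^{\ell\max\phi_2}\ge e^{\eta\ell}.
\]

\textit{Step 2. Drift and bracket of $\zeta$.} Three terms make up the drift of $\langle\psi_k\rangle$.
\begin{itemize}
\item The motion of the frame gives $-2\gamma\ell\langle\phi_k'\psi_k\rangle$.
\item Mutation gives $\ell\langle(\phi_k'^2+o(1))\psi_k\rangle$. This follows from \textsc{Taylor}'s formula, (\ref{units}) and $\ell\sigma/\xx=O(\sqrt w)$.
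\item Resampling gives $\ell\langle(\id-\bar\xi+o(1))\psi_k\rangle$. This follows from (\ref{sel}), $s(z)=s(z_0)+O(\xx)$ and $W^2=o(\xx)$.
\end{itemize}
By (\ref{sub}), the drift of $\zeta$ is at least $\ell(\frac\eta3\Omega-\bar\xi\zeta)$. Its jumps are $O(e^{(1-\eta)\ell}/K)=o(1)$. By (\ref{units}), its bracket rate is at most
\[
C\frac\ts K\langle(\psi_1+\psi_2)^2\rangle\le C\ell^{1/3}e^{-\eta\ell}\,\Omega=o(\Omega).
\]
Consequently, while $\zeta\ge1$,
\begin{equation}\label{inv}
\text{the drift of }\frac1\zeta\text{ is at most }\ \frac{\ell\bar\xi}\zeta-\frac{\eta\ell\,\Omega}{4\zeta^2}.
\end{equation}

\textit{Step 3. Conclusion.} Since $|\bar\xi|\le C$ and $\Omega\ge e^{\eta\ell}$, the right-hand side of (\ref{inv}) is at most $C\ell e^{-\eta\ell}$, whatever the value of $\zeta\ge1$. Also $1/\zeta_{t_*}\le e^{-\eta\ell}$. So the probability that $\zeta$ falls below $1$ before $\varsigma\wedge A$ is $O(\ell e^{-\eta\ell})$. We stop the process if it does.

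By (\ref{inv}), $\zeta_t^{-1}\exp(-\ell\int_{A-1}^t\bar\xi)$ is a positive supermartingale on $[A-1,A]$, up to stopping, and its initial value is at most $1$. If there is no stopping and $\bar\xi\le-2$ on all of $[A-1,A]$, its final value is at least $e^{\ell}$. This has probability at most $e^{-\ell}$.

Outside these events, $\bar\xi_t>-2$ for some $t\in[A-1,A]$. This means that $z_t-z_{t_*}\ge(2\gamma(A-2)-\gamma^2-5)\xx$. As $\hat z$ is nondecreasing and $|z-\hat z|\le\xx$, we get
\[
\hat z_A-z_0\ge(2\gamma A-4\gamma-\gamma^2-7)\xx\ge(2\gamma A-15)\xx .\qedhere
\]
\end{proof}

\subsection{End of the proof of Theorem \ref{T2}}

Let $f:=(24sD^2)^{1/3}$. This is the right-hand side of (\ref{ODE2}), and it is \textsc{Lipschitz} on $J$. Put $\tau_K:=v_K\tau$, and let $Z_t$ and $\widehat Z_t$ be the values of $z$ and $\hat z$ at time $(t/v_K)\wedge\tau$. Define
\[
\Delta_t:=\widehat Z_t-x_0-\int_0^{t\wedge\tau_K}f(Z_r)\dd r,\qquad\mathcal O:=\sup_{t\le t'\le T}(\Delta_t-\Delta_{t'}).
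\]

\textit{Step 1. The martingale part.} We have $\E\widehat Z_T=\E Z_T\le C$. The bracket of $Z-\widehat Z$ at time $T$ is at most $C(\widehat Z_T-x_0+\sigma^2T/v_K)/K$, and $\sigma^2/v_K\to0$. So $\sup_{t\le T}|Z_t-\widehat Z_t|\to0$ in $L^2$. Since $\widehat Z$ is monotone, for any grid $(t_k)$ of $[0,T]$ with mesh at most $h$,
\begin{equation}\label{grid}
\E\sum_k\int_{t_k}^{t_{k+1}}|Z_t-Z_{t_k}|\dd t\le Ch+o(1).
\end{equation}

\textit{Step 2. Lower bound.} Let $\eps>0$, and take $t_k=kh$ with $h:=A_1w$ for a large constant $A_1$. In the units of Lemma \ref{lower}, each interval has length $A\asymp A_1$. Choose $\gamma$ close to $3^{1/3}$ and then $A_1$ large, so that $2\gamma-15/A\ge(1-\eps)24^{1/3}$. By Lemma \ref{lower}, (\ref{units}) and the \textsc{Markov} property, uniformly in $k$,
\[
\P\Big(\tau_K>t_{k+1},\ \widehat Z_{t_{k+1}}-\widehat Z_{t_k}<(1-\eps)hf(Z_{t_k})\Big)\longrightarrow0 .
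\]
The increments of $\widehat Z$ are nonnegative, and an incomplete interval lowers $\Delta$ by at most $Ch$. Summing over $k$ and using (\ref{grid}), we get $\E\mathcal O\le C\eps+o(1)$. Hence $\E\mathcal O\to0$.

\textit{Step 3. Upper bound.} Now take $t_k=kT/n$ with $n$ fixed. Let $\gamma(z):=(3s(z)/D(z))^{1/3}$. Since $f(z)=\frac43\gamma(z)D(z)+2s(z)/\gamma(z)^2$, we have
\[
f_{\gamma(z'),\eps}(z)\le f(z)+C(\eps+|z-z'|)\qquad\text{for }z,z'\in J .
\]
On $[t_k,t_{k+1}]$, apply Lemma \ref{upper} and \textsc{Dynkin}'s formula with $\gamma=\gamma(Z_{t_k})$, conditionally on the past at time $t_k$. Summing over $k$ and using (\ref{grid}), we get $\E\Delta_T\le C(\eps+1/n)+o(1)$. Hence $\limsup\E\Delta_T\le0$.

\textit{Step 4. Conclusion.} For $t\le T$ we have $-\mathcal O\le\Delta_t\le\Delta_T+\mathcal O$, and $\Delta_T+\mathcal O\ge0$. So $\sup_{t\le T}|\Delta_t|\to0$ in $L^1$. By Step 1 and \textsc{Gronwall}'s lemma, $\sup_{t\le T\wedge\tau_K}|Z_t-y_t|\to0$ in probability. In particular, the probability that $\tau_K\le T$ because the mean has left $J$ tends to $0$. With Lemma \ref{width}, this gives $\P(\tau_K\le T)\to0$, and the theorem follows. \qed

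\subsection{Proofs of Corollaries \ref{iff} and \ref{asymp}}

\begin{proof}[Proof of Corollary \ref{iff}]
If $\alpha_K\to0$, apply Theorem \ref{T1}. If $\alpha_K\to\alpha\in(0,\infty)$ along a subsequence, the limit along it solves (\ref{ODE1}). By (\ref{Psi}), its initial speed differs from that of the CEAD.

It remains to show that the limit is constant when $\alpha_K\to\infty$. Passing to subsequences, there are two cases. If $\sigma\log K\to0$, the claim follows from Theorem \ref{T2}, because
\begin{equation}\label{ratio}
v_K/K\sigma^2=\ell^{1/3}e^{-\ell}\longrightarrow0 .
\end{equation}
If $\sigma\log K\ge c$, the number $\mathcal N$ of events before time $T/K\sigma^2$ is dominated by a \textsc{Poisson} variable with mean $C(\log K)^2$. The diameter stays below $C(1+\mathcal N)$, so each event moves the mean by at most $C(1+\mathcal N)/K$. The total displacement therefore tends to $0$.
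\end{proof}

\begin{proof}[Proof of Corollary \ref{asymp}]
Use the reference model of Section \ref{fast}. Let $a_n\to\infty$ and $t_n:=a_n^{2/3}(\frac23\log a_n)^{-1/3}$. By Theorem \ref{T1}, we can choose $K_n\uparrow\infty$ such that, with $\sigma=a_nK_n^{-3/2}$, we have $\sigma\log K_n\le1/n$, and the mean trait at time $t_n/K_n\sigma^2$ is within $1/n$ of $t_n\Psi(a_n)$ with probability at least $1-1/n$. By the identity in (\ref{ratio}), this time is $1/v_{K_n}$. Theorem \ref{T2} along $(K_n)$ then gives $t_n\Psi(a_n)\to24^{1/3}$, which is the claim.
\end{proof}

\end{document}
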